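\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,enumitem}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defi}[teo]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Uu}{\mathcal U}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Ww}{\mathcal W}
\newcommand{\Dv}{\mathsf D}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Bif}{Bif}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\title[Higher bifurcations and infinitely many sinks]{Higher bifurcations and infinitely many sinks for endomorphisms of $\P^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a generic holomorphic endomorphism of $\P^2$, of any degree $d\ge2$, is stable, or is weakly dominated, or has infinitely many attracting cycles. Weak domination means that, for all nearby maps, the two eigenvalues of each repelling cycle in the small Julia set have different moduli. On an open and dense subset of the maps which are not limits of weakly dominated ones, we also show that the bifurcation current and the bifurcation measure have the same support. This carries a theorem of Astorg and Bianchi on polynomial skew products over to the space of all endomorphisms. As an application, every Latt\`es map of $\P^2$ is a limit of maps with infinitely many attracting cycles.
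\end{abstract}

\maketitle

\section{Introduction}

Let $\Hh_d$ be the space of holomorphic endomorphisms of $\P^2$ of degree $d\ge2$, and let $N:=\dim\Hh_d-8\ge9$ be the dimension of its quotient by conjugacy. For $f\in\Hh_d$ we denote by $J$ the support of the equilibrium measure and by $L(f)$ the sum of its Lyapunov exponents. Following \cite{BB,BBD}, the \emph{bifurcation current} is $T:=dd^cL$, the \emph{bifurcation locus} is $\Bif:=\Supp T$, and the maps outside $\Bif$ are \emph{stable}. The power $T^N$ is the pull-back of the \emph{bifurcation measure} of the moduli space.

For rational maps, any bifurcation can be used to create an attracting cycle, and at most $2d-2$ such cycles coexist. In dimension two, a bifurcation only guarantees that one eigenvalue of a cycle crosses the unit circle. On the other hand, special constructions give maps with infinitely many attracting cycles \cite{Gav,Buz}, as in the work of Newhouse \cite{New}. The bifurcation locus is also known to have interior points \cite{Duj,Taf,Bie}. It is natural to ask which bifurcations lead to the Newhouse phenomenon.

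A second question comes from the work of Astorg and Bianchi \cite{AB}. For polynomial skew products over a suitable base, they proved that one bifurcation produces as many independent ones as the dimension allows, so that all the powers of $T$ have the same support. In the full space $\Hh_d$, Gauthier, Taflin and Vigny \cite{GTV} constructed an open set contained in $\Supp T^N$.

We show that both phenomena occur as soon as the dynamics on $J$ robustly fails to have a preferred direction. A repelling cycle contained in $J$ is \emph{balanced} if its two eigenvalues have the same modulus. A map is \emph{weakly dominated} if it has a neighbourhood in $\Hh_d$ in which no map has a balanced cycle. We denote by $\Dd$ the open set of weakly dominated maps.

\begin{teo}\label{t:main}
For every $d\ge2$ there is an open set $\Uu\subset\Hh_d\setminus\Dd$ such that $\Uu\cup\Dd$ is dense in $\Hh_d$ and the following hold.
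\begin{enumerate}
\item $\Uu\cap\Supp T=\Uu\cap\Supp T^2=\dots=\Uu\cap\Supp T^N$.
\item Every map in a residual subset of $\Uu\cap\Bif$ has infinitely many attracting cycles, which accumulate on $J$.
\end{enumerate}
\end{teo}

\begin{cor}\label{c:tri}
Every map in a residual subset of $\Hh_d$ is stable, or is weakly dominated, or has infinitely many attracting cycles.
\end{cor}

This is a holomorphic counterpart of the dichotomies of Ma\~n\'e \cite{Man} and Bonatti--D\'iaz--Pujals \cite{BDP} for $C^1$-generic diffeomorphisms. Their proofs modify the derivative freely along a periodic orbit, which is impossible in a finite-dimensional family. Some form of domination has to appear in the statement: if $f$ expands an invariant cone field near $J$, no nearby map has an attracting cycle there, and this is compatible with robust bifurcations \cite{Duj}. Our notion is formulated in terms of cycles, and we do not prove that it implies a dominated splitting on all of $J$.

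The next criterion applies to a given map. For a repelling cycle $q$, set $\tau_q:=\tr^2/\det$, evaluated on the differential of the return map. This function is holomorphic in the parameter, and $q$ is balanced if and only if $\tau_q\in[0,4]$.

\begin{teo}\label{t:crit}
Let $f\in\Hh_d$ have a balanced cycle $q$. Assume that $f$ is a bifurcation parameter in the hypersurface where $\tau_q$ is kept constant, that is, $f\in\Supp\big(T\wedge[\tau_q=\tau_q(f)]\big)$. Then $f\in\overline{\Uu\cap\Bif}$. In particular, $f$ belongs to $\Supp T^N$ and is a limit of maps with infinitely many attracting cycles.
\end{teo}

\begin{cor}\label{c:ex}
The conclusion of Theorem \ref{t:crit} holds for every Latt\`es map of $\P^2$, for the symmetric square of every non-$J$-stable rational map, and for the product $(P,P)$ of every non-$J$-stable polynomial with itself.
\end{cor}

Thus the equality $J=\P^2$ is not robust at any Latt\`es map. Combined with a theorem of Taflin, our results also give open sets.

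\begin{cor}\label{c:open}
For every $d\ge2$, the set $\Uu\cap\Bif$ has non-empty interior.
\end{cor}

The proof of Theorem \ref{t:main} has two parts.

The first one, in Section \ref{s:robust}, shows that one balanced cycle produces an open set of parameters in which new balanced cycles appear along \emph{every} submanifold of codimension less than $N$. Near an almost balanced cycle, the action on tangent directions has a covering property. This is a blender in the sense of Bonatti and D\'iaz \cite{BD96}, used for tangencies as in \cite{BD12}; coverings produced by an almost neutral multiplier appear in \cite{Duj,Taf}. The main point is to prove that the resulting tangencies unfold in every direction of the moduli space. We deduce this from the independence of multipliers, due to Gorbovickis and Taflin \cite{GT}.

The second part, in Section \ref{s:multi}, turns a balanced cycle and a Misiurewicz relation into either one more relation or a superattracting cycle. The idea of creating a new relation by iterating a postcritical curve at a repelling point, while a multiplier varies, is taken from \cite{AB}. The results above are proved in Section \ref{s:proofs}, and a lemma on invariant webs is proved in the Appendix.

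\section{Notations and preliminary results}

\subsection{Notations and known results}
We write $f_\lam$ for the map with parameter $\lam\in\Hh_d$. We denote by $\mu$ its equilibrium measure and by $C$ its critical curve, and we set $V_l:=\bigcup_{j=1}^lf^j(C)$ and $PC:=\bigcup_lV_l$.

A \emph{repelling point} always means a repelling periodic point in $J$. Such points are dense in $J$ \cite{BrD1}. They remain in $J$ under perturbation, since $J$ is closed, totally invariant and lower semicontinuous in $\lam$. The measure $\mu$ gives no mass to proper analytic sets, and $L$ is continuous and plurisubharmonic \cite{DS}. A preimage $y\in f^{-n}(x)$ is \emph{regular} if $Df^n(y)$ is invertible. We use the following results.

\begin{enumerate}[label=\textbf{(K\arabic*)},leftmargin=*]
\item\label{K1} \cite{GT} The variety of maps in $\Hh_d$ marked with finitely many periodic points, of prescribed periods and in distinct cycles, is irreducible. Any $N$ eigenvalue functions of distinct cycles of periods at least $5$ are algebraically independent.
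\item\label{K2} \cite{BrD2} For $\eta>0$ there is $l=l(\eta,d)$ with the following property. Let $\Lambda$ be a line not contained in $PC$ and let $\Delta\Subset\Lambda\setminus V_l$ be a Jordan domain. For large $n$, the map $f^n$ has at least $(1-\eta)d^{2n}$ inverse branches defined near $\Delta$, and they send $\Delta$ to sets of diameter $O(d^{-n/2})$.
\item\label{K3} \cite{BrD2,DS} For $f$ in a dense Zariski open set, the preimages of every point equidistribute towards $\mu$.
\item\label{K4} \cite{BBD} In any holomorphic family, the bifurcation locus is the closure of the set of parameters at which a repelling point lies non-persistently on $f^n(C)$ for some $n$.
\end{enumerate}
From now on, $l$ is the integer $l(1/2,d)$.

\subsection{General maps}

\begin{lem}\label{l:general}
Outside a countable union of proper algebraic subsets of $\Hh_d$:
\begin{enumerate}[label=(\alph*)]
\item no cycle meets $PC$;
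\item the four eigenvalues of any two distinct cycles are multiplicatively independent;
\item for any three cycles of distinct periods, the differentials $d\tau$ are linearly independent;
\item for any $N$ distinct cycles of periods at least $5$ and any choice of one eigenvalue of each, the differentials of these eigenvalues are linearly independent.
\end{enumerate}
\end{lem}

\begin{proof}
Item (d) is part of \ref{K1}. By irreducibility, for each of the other conditions it is enough to give one marked example with the prescribed periods. For (a), take the power map and a cycle in $(\C^*)^2$.

For (b) and (c), take $(z,w)\mapsto(z^d+c,\,w^d+a(z))$ with $a$ affine and $c$ small. Let $z_1$ and $z_2$ be the fixed points of $z^d+c$ near $0$ and $1$. Their multipliers $\nu_1(c),\nu_2(c)$ are multiplicatively independent functions, and $c,a(z_1),a(z_2)$ are independent variables. A cycle of period $n$ over $z_i$ has eigenvalues $\nu_i^n$ and a non-constant function of $a(z_i)$. Taking one cycle in each fibre gives (b). For (c), take two cycles over $z_1$ and one over $z_2$, and note that the vertical multipliers of the first two do not vanish simultaneously.
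\end{proof}

Let $\Hh'$ be a dense Zariski open set on which \ref{K3} holds, $C$ is a smooth reduced curve, $C\not\subset V_l$, and there is no non-zero $X\in H^0(\P^2,\Sym^2T\P^2)$ such that
\begin{equation}\label{e:X}
Df(X)=c\,X\circ f\quad\text{for some }c\in\C^*.
\end{equation}
Such a set exists. Smoothness of $C$ is generic by transversality. If a smooth $C$ is contained in $V_l$, it is a periodic curve and contains a cycle, against (a). Finally, \eqref{e:X} is a Zariski closed condition on $f$. It forces one of $\alpha^2,\alpha\beta,\beta^2$ to equal $c^n$ at each cycle of period $n$ and eigenvalues $\alpha,\beta$ where $X\neq0$, against (b).

\begin{lem}\label{l:regular}
If $f\in\Hh'$ and $x\notin V_l$, the regular preimages of $x$ accumulate at every point of $J$.
\end{lem}

\begin{proof}
Let $O$ be an open set meeting $J$, and set $l':=l(\mu(O)/2,d)$. By \ref{K2}, at least half of the $n$-th preimages of $x$ are regular. By \ref{K3}, the proportion of them lying in $V_{l'}$ tends to $0$. So $x$ has a regular preimage $x'\notin V_{l'}$. By \ref{K2} and \ref{K3} again, $x'$ has a regular preimage in $O$.
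\end{proof}

\subsection{Loops}
Let $q$ be a repelling point with distinct non-resonant eigenvalues. This is the case if $q$ is balanced and $\tau_q\ne4$. We use linearizing coordinates on a bidisc $B$ centred at $q=0$, depending holomorphically on $\lam$, in which the return map is $A=\mathrm{diag}(\alpha,\beta)$.

The \emph{slope} of the vector $(\zeta,1)$ is $\zeta\in\P^1$, and $[M]$ is the M\"obius map induced on slopes by a matrix $M$. Thus $[A^{-1}]$ is the multiplication by
\[\psi:=\beta/\alpha.\]
A \emph{loop} is an inverse branch $g$ of an iterate $f^n$, $n\ge0$, defined near $q$ and such that $g(0)\in B$. We set $H_g:=[Dg(0)]$. Loops persist for nearby parameters. If $g,g'$ are loops, so is $g\circ A^{-n}\circ g'$ for large $n$, and
\begin{equation}\label{e:compose}
H_{g\circ A^{-n}\circ g'}=[Dg(A^{-n}g'(0))]\circ\psi^nH_{g'}.
\end{equation}

The following lemma is proved in the Appendix.

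\begin{lem}\label{l:twist}
Let $f\in\Hh'$ and let $q\notin V_l$ be a balanced point such that $\psi$ is not a root of unity. For every $\kappa\in\P^1$ there are loops $g,g'$ with $H_g(\kappa)\in\C^*$ and $H_{g'}^{-1}(\kappa)\in\C^*$.
\end{lem}

\subsection{Typical parameters}

\begin{defi}
A parameter in $\Hh'$ is \emph{typical} if it satisfies (a)--(d) and moreover:
\begin{enumerate}[label=(\alph*),start=5]
\item infinitely many repelling cycles have $\tau\notin\R$;
\item no loop $g$ with $g(0)\ne0$, at any repelling point, is an affine map in the linearizing coordinates.
\end{enumerate}
\end{defi}

\begin{lem}\label{l:typical}
On an open subset of $\Hh_d$, let $S$ be a positive closed $(1,1)$-current with continuous potentials, or a product of two such currents. Typical parameters are dense in $\Supp S$.
\end{lem}

\begin{proof}
The current $S$ gives no mass to proper analytic sets, so these are nowhere dense in $\Supp S$. By Baire's theorem it remains to treat (e) and (f).

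The set of parameters where a given loop $g$ is affine is analytic. Suppose that it has interior, and set $M:=Dg(0)$. The fixed points of the maps $A^{-n}\circ g$ then give infinitely many cycles whose eigenvalues only depend on the five functions $\alpha,\beta,M_{11},M_{22},\det M$. Since $N>5$, this contradicts (d).

Now take three repelling cycles of distinct periods, and suppose that $\tau_1,\tau_2,\tau_3$ are real on an open piece of $\Supp S$. By (c), we can assume that they are part of a coordinate system there. From $(\operatorname{Im}\tau_j)^2S=0$ we get $i\,d\tau_j\wedge d\bar\tau_j\wedge S=0$ for $j=1,2,3$. Since $S$ has bidegree at most $(2,2)$, its trace measure vanishes, a contradiction. Hence, generically in $\Supp S$, each such triple contains a cycle with $\tau\notin\R$.
\end{proof}

\section{Balanced cycles in every direction}\label{s:robust}

\begin{defi}\label{d:U}
We let $\Uu$ be the set of parameters having a neighbourhood $U\subset\Hh'$ with the following property. Every connected, locally closed complex submanifold $V\subset U$ of codimension less than $N$ contains a parameter with a balanced point $q\notin V_l$ such that $\tau_q$ is non-constant on $V$.
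\end{defi}

The set $\Uu$ is open and disjoint from $\Dd$. This section is devoted to the following result.

\begin{prop}\label{p:robust}
Let $\lam_0$ be a typical parameter with a balanced point $q$. Up to exchanging the two coordinates at $q$, every $\lam$ close enough to $\lam_0$ with $|\psi(\lam)|<1$ belongs to $\Uu$.
\end{prop}

We fix $\lam_0$ and $q$. By (b), $\psi(\lam_0)$ is not a root of unity.

\subsection{Loops of almost rank one}
Let $s$ be a repelling point with $\tau_s\notin\R$. Write its linearized return map as $A_s=\mathrm{diag}(\alpha_s,\beta_s)$, with $|\alpha_s|>|\beta_s|$. Then $\rho:=\beta_s/\alpha_s$ is not real.

By Lemma \ref{l:regular} there are an inverse branch $g$ sending $s$ into $B$ and an inverse branch $g'$ sending $q$ into the chart of $s$. For large $m$, the loops
\[h_m:=g\circ A_s^{-m}\circ g'\]
are defined on a fixed neighbourhood of $(\lam_0,0)$, on which $\beta_s^mDh_m$ converges uniformly to a matrix of rank one. At the origin, the image and the kernel of the limit have slopes
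\[u:=[Dg(0)](0),\qquad k:=[Dg'(0)]^{-1}(\infty).\]
They are holomorphic in $\lam$. We call $u$ the \emph{image slope} of $g$.

\begin{lem}\label{l:uk}
Up to exchanging the coordinates at $q$, we can choose $g,g'$ so that $0<|k|<|u|<\infty$ at $\lam_0$.
\end{lem}

\begin{proof}
Let $\gamma$ be a loop and $|t|=1$. Replacing $g$ by $\gamma\circ A^{-n}\circ g$, with $n$ large and $\psi^n$ close to $t$, makes the image slope arbitrarily close to $H_\gamma(tu)$. Similarly, $k$ can be made close to $H_\gamma^{-1}(k)$. By Lemma \ref{l:twist} we can thus assume that $u,k\in\C^*$.

Suppose that $|u|=|k|$ for all such choices. Then every $H_\gamma$ preserves the circle $|\zeta|=|k|$, so $\tr^2/\det$ is real on $D\gamma(0)$. Replacing $g$ by $A^{-1}\circ g$ if necessary, we have $u\ne k$. The value of $\tr^2/\det$ on $Dh_m(0)$ is then $(c+o(1))\rho^{-m}$ with $c\ne0$. This contradicts $\rho\notin\R$. So we can have $|u|\ne|k|$, and exchanging the coordinates inverts all slopes.
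\end{proof}

We fix $u$, $k$ and the loops $h_m$ accordingly.

\subsection{Test functions}
We work in an affine chart of $\Hh_d$. By (d) and (e), there are repelling points $s_1,\dots,s_N$ with $\tau_{s_i}\notin\R$ and an $N$-dimensional space $E$ of tangent vectors on which the $d\beta_{s_i}$ are independent at $\lam_0$. For $(a,v)\in\C\times E$ and a non-vanishing holomorphic function $F$ of $\lam$, set
\[\Dv_{a,v}F:=\frac{dF(v)}F+a\log|F|.\]
This expression is linear in $(a,v)$ and turns products into sums. A \emph{test function} is a germ $F=H_\gamma(tu)$, where $\gamma$ is a loop and $t$ is a constant of modulus $1$, such that $|k|<|F|<\infty$ at $\lam_0$.

\begin{lem}\label{l:test}
For every $(a,v)\ne0$ there is a test function $F$ such that $\Dv_{a,v}F\ne\Dv_{a,v}k$ at $\lam_0$.
\end{lem}

\begin{proof}
If $v=0$, take $F=u$. Otherwise choose $s=s_i$ with $d\beta_s(v)\neq0$, and use the notations $A_s$, $\rho$ for this point.

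We first find a non-affine inverse branch $\gamma_1$, sending $s$ into $B$, whose image slope is close to $u$. Start from any branch $\gamma_0$ sending $s$ into $B$. Fix a large $m$. For suitable large $n,n'$, both
\[h_m\circ A^{-n}\circ\gamma_0\quad\text{and}\quad h_m\circ A^{-n'}\circ h_m\circ A^{-n}\circ\gamma_0\]
have image slope close to $u$. If both were affine, $h_m$ would be affine, against (f).

By Lemma \ref{l:regular}, we can choose a branch $\gamma_2$ sending $q$ to a point $y=(y_1,y_2)$ of the chart of $s$ with $y_1y_2\ne0$. For $|t|=1$, set $\xi:=[D\gamma_2(0)](tu)$ and
\[\Phi(b,r):=[D\gamma_1(rby_1,by_2)](r\xi).\]
We can choose $t$ so that, at $\lam_0$, we have $\xi\in\C^*$ and $\Phi$ depends on $b$. Indeed, if $\Phi$ is independent of $b$ for three values of $\xi$, then $[D\gamma_1]$ is constant. So $D\gamma_1=c(x)D\gamma_1(0)$ for a scalar function $c$. The symmetry of second derivatives forces $c$ to be constant, and $\gamma_1$ is affine.

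For large $j$, the loop $\gamma_1\circ A_s^{-j}\circ\gamma_2$ gives the test function $F_j=\Phi(\beta_s^{-j},\rho^j)$. Expand $\log\Phi=\sum c_{\iota\kappa}(\lam)b^\iota r^\kappa$. At $\lam_0$ we have $c_{01}\ne0$, and $c_{\iota\kappa}\ne0$ for some $\iota\ge1$. The numbers $\theta_{\iota\kappa}:=\beta_s^{-\iota}\rho^\kappa$ are pairwise distinct by (b), and
\[
\Dv_{a,v}F_j=\sum\Big(j\,c_{\iota\kappa}\frac{d\theta_{\iota\kappa}(v)}{\theta_{\iota\kappa}}+dc_{\iota\kappa}(v)\Big)\theta_{\iota\kappa}^j+a\operatorname{Re}\sum c_{\iota\kappa}\theta_{\iota\kappa}^j.
\]
Suppose that this is independent of $j$ for large $j$. The sequences $\theta^j$ and $j\theta^j$ are linearly independent, and only finitely many $\theta_{\iota\kappa}$ exceed a given modulus. Considering the terms by decreasing modulus, we see that the coefficient of each $j\theta_{\iota\kappa}^j$ vanishes. This gives $d\rho(v)=0$ and then $d\beta_s(v)=0$, a contradiction.
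\end{proof}

By linearity, there are finitely many test functions $F_i=H_{g_i}(t_iu)$ and a constant $c_0>0$ such that, for all $\lam$ near $\lam_0$ and all $(a,v)\in\C\times E$,
\begin{equation}\label{e:span}
\max_i|\Dv_{a,v}F_i-\Dv_{a,v}k|\ge c_0(|a|+|v|).
\end{equation}

\subsection{Proof of Proposition \ref{p:robust}}\

\smallskip\noindent\emph{Step 1: choice of the constants.}
Let $\Omega\subset\P^1$ be the complement of a small closed disc centred at $k(\lam_0)$. It contains $0$ and a neighbourhood of the circle $|\zeta|=|u(\lam_0)|$. Fix a small ball $W$ centred at $\lam_0$. Below, $\delta>0$ is small, and the constants in $O(\cdot)$ depend neither on $\delta$ nor on the choices made after it.

Choose $h:=h_m$ with $m$ large, and then a small bidisc $B_0$ centred at $0$. Set $K(x):=[Dh(x)]^{-1}(\infty)$. We can ensure that, for $\lam\in W$ and $x\in B_0$,
\begin{equation}\label{e:close}
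\Big|\log\frac{[Dh(x)](\zeta)}u\Big|<\delta,\qquad
\Big|\log\frac{K(x)}k\Big|<\delta,\qquad
\Big|\log\frac{[Dg_i(x)](\zeta')}{H_{g_i}(\zeta')}\Big|<\delta.
\end{equation}
Here $\zeta\in\Omega$, and $\zeta'$ is in a fixed neighbourhood of $t_iu(\lam_0)$. Set
\[\omega_i:=e^{-3\delta}t_iu(\lam_0),\qquad\Delta_i:=\{|\log(\zeta/\omega_i)|<\delta\}.\]
Choose $0<\eps<\delta$ and shrink $B_0$ so that, for $e\in\{h,g_i\}$, $x\in B_0$ and $\lam$ near $\lam_0$,
\begin{equation}\label{e:cover}
|\log(\zeta/H_e(\omega_i))|<2\eps\quad\Longrightarrow\quad[De(x)]^{-1}(\zeta)\in\Delta_i.
\end{equation}
Next choose $n_*$ such that the following hold for $n\ge n_*$ and $\lam\in W$. First, $A^{-n}B\subset\frac12B_0$. Second, if $Z=K$, or if $Z$ is any holomorphic map from $B_0$ to some $\Delta_i$, then $|\log(Z/Z(0))|<\eps$ on $A^{-n}B$. This is possible by the Schwarz lemma.

Finally, let $\lam$ be very close to $\lam_0$, with $|\psi(\lam)|<1$. Finitely many powers $\psi(\lam_0)^n$, $n\ge n_*$, are almost dense in the unit circle, and $|\psi(\lam)|$ is close to $1$. Hence every point $z$ of a fixed annulus $\{c\le|z|\le1\}$ satisfies
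\begin{equation}\label{e:dense}
|\log(\psi(\lam)^n/z)|<\eps\quad\text{for some }n\ge n_*.
\end{equation}
For fixed $\lam$, these integers $n$ are bounded.

Let $V$ be a submanifold through $\lam$ of codimension less than $N$. We must find a balanced point as in Definition \ref{d:U}. Take $v\ne0$ in $T_\lam V\cap E$, and define $a$ by the condition $\Dv_{a,v}\psi=0$ at $\lam$. Normalize so that $|a|+|v|=1$, and write $\Dv:=\Dv_{a,v}$. Fix an index $i$ realizing \eqref{e:span}.

\smallskip\noindent\emph{Step 2: an infinite itinerary.}
Set $e_0:=g_i$ and $e_j:=h$ for $j\ge1$. At the parameter $\lam$, we define integers $n_j\ge n_*$, maps $\gamma_j:=A^{-n_j}\circ e_j$, and functions $Z_j$ on $B_0$ by $Z_0:=K$ and
\[Z_{j+1}(x):=[De_j(x)]^{-1}\big(\psi^{-n_j}Z_j(\gamma_j(x))\big),\]
in such a way that $Z_j(B_0)\subset\Delta_i$ for all $j\ge1$.

Suppose that $Z_j$ has been constructed. The ratio $Z_j(0)/H_{e_j}(\omega_i)$ has modulus bounded below and smaller than $1$. For $j=0$ this follows from $|k|<|F_i|$. For $j\ge1$ it follows from $|Z_j(0)|\le e^{-2\delta}|u(\lam_0)|$ and \eqref{e:close}. Choose $n_j$ by applying \eqref{e:dense} to this ratio. The choice of $n_*$ and \eqref{e:cover} give $Z_{j+1}(B_0)\subset\Delta_i$.

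We now freeze the bounded sequence $(n_j)$ and let the parameter vary. For $R\ge1$, define $x^R_{R+1}:=0$, $\zeta^R_{R+1}:=0$ and, for $0\le j\le R$,
\begin{equation}\label{e:rec}
x_j^R:=\gamma_j(x^R_{j+1}),\qquad\zeta_j^R:=\psi^{n_j}[De_j(x_{j+1}^R)](\zeta^R_{j+1}).
\end{equation}
Each $\gamma_j$ maps $B_0$ into $\frac12B_0$. So, as $R\to\infty$, the $x_j^R$ converge to holomorphic maps $x_j:W\to B_0$.

For $j\ge1$ and parameters in a small neighbourhood of $\lam$, the M\"obius maps in \eqref{e:rec} send $\Omega$ into an $O(\delta)$-neighbourhood of $\omega_i$. They are therefore uniform contractions of $\Omega$. On this neighbourhood of $\lam$, the $\zeta_j^R$ converge to uniformly bounded holomorphic functions $\zeta_j$. At $\lam$, the sequence $Z_j(x_j)$ satisfies the same recursion as $\zeta_j$ and lies in $\Delta_i$ for $j\ge1$, so the two sequences coincide. In particular,
\begin{equation}\label{e:tang}
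\zeta_0=K(x_0)\quad\text{at }\lam.
\end{equation}

\smallskip\noindent\emph{Step 3: transversality.}
All derivatives are taken at $\lam$. The maps $x_j$ are defined on the fixed ball $W$, so we can substitute them in \eqref{e:close} and use Cauchy estimates. Since $\Dv\psi=0$, the recursion gives
\[\Dv\zeta_j=\Dv u+O(\delta)\,(1+|\Dv\zeta_{j+1}|)\qquad(j\ge1).\]
The sequence $\Dv\zeta_j$ is bounded, by Cauchy estimates on the small neighbourhood of $\lam$. Taking the supremum over $j$, we obtain $\Dv\zeta_1=\Dv u+O(\delta)$.

We also have $\zeta_1(\lam)=t_iu(\lam)+O(\delta)$. Hence the derivatives of $\zeta_1$ and $t_iu$ along $v$ differ by $O(\delta)$. It follows that
\[\Dv\zeta_0=\Dv F_i+O(\delta),\qquad\Dv\big(K(x_0)\big)=\Dv k+O(\delta).\]
If $\delta$ is small, \eqref{e:span} gives $\Dv(\zeta_0/K(x_0))\ne0$. In view of \eqref{e:tang}, this means that $\zeta_0/K(x_0)$ has non-zero derivative along $v$.

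\smallskip\noindent\emph{Step 4: a cycle of trace zero.}
By Hurwitz's theorem, for large $R$ the function $\zeta_0^R-K(x_0^R)$ vanishes at some $\lam_1\in V$ close to $\lam$, and does not vanish identically on $V$. Consider the loop $G:=h\circ\gamma_0\circ\dots\circ\gamma_R$ and the matrix $M:=DG(0)$. The equality $\zeta_0^R=K(x_0^R)$ means that $H_G(0)=\infty$, that is, $M_{22}=0$.

For large $n$, the map $A^{-n}\circ G$ is a contraction of a small bidisc centred at $q$. Its fixed point $q_n$ is a repelling point, and $q_n\to q$. Thus $q_n\notin V_l$. Since $|\psi|<1$, we have, uniformly near $\lam_1$,
\[\beta^n\tr D(A^{-n}\circ G)(q_n)=\psi^nM_{11}+M_{22}+o(1)\longrightarrow M_{22}.\]
So this trace vanishes at some parameter of $V$, but not identically. At that parameter $q_n$ is balanced, and $\tau_{q_n}$ is non-constant on $V$. \qed

\section{Creating multiple bifurcations and attracting cycles}\label{s:multi}

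\subsection{Relations}

\begin{defi}
A \emph{relation} at $\lam_1\in\Hh'$ is an equality $f^n(c)=p$, where $p$ is a repelling point (the \emph{target}), $c\in C\setminus V_l$, and $Df^n$ does not vanish on $T_cC$.
\end{defi}

The map $(\lam,z)\mapsto(\lam,f_\lam^n(z))$ embeds a neighbourhood of $(\lam_1,c)$ in the critical hypersurface onto a \emph{sheet} $\{P(\lam,z)=0\}$, with $\partial_zP\ne0$. We identify the relation with the function
\[r(\lam):=P(\lam,p(\lam)).\]
The relation holds at all nearby zeros of $r$. By (a) we have $r\not\equiv0$, so $\{r=0\}\subset\Bif$ by \ref{K4}. We say that $m$ relations are \emph{independent} if their common zero set has codimension $m$.

\begin{lem}\label{l:supp}
A parameter with $N$ independent relations belongs to $\Supp T^N$.
\end{lem}

\begin{proof}
Since $L$ is continuous, it is enough to prove this in an $N$-dimensional slice in which the parameter is an isolated common zero. Parametrize the critical curve near the $j$-th critical point as $c_j(\lam,w_j)$. On the $2N$-dimensional space of the $(\lam,w_1,\dots,w_N)$, the marked points $c_j$ land on their targets at an isolated point.

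Let $\widehat T$ be the Green current of the family. By \cite[Section 2.1]{Gau}, this isolated point is in the support of $\bigwedge_jc_j^*\widehat T^2$. The projection of this measure to the slice is bounded by a multiple of $T^N$, see \cite[Section 1.2]{GTV}.
\end{proof}

We will change targets as follows. Let $r=P(\lam,p(\lam))$ be a relation and let $q\notin V_l$ be a repelling point. By Lemma \ref{l:regular}, there is an inverse branch sending $q$ close to $p$. Composing it with the iterates of the inverse branch fixing $p$, we obtain branches $\gamma_j$ such that
\begin{equation}\label{e:retarget}
P(\lam,\gamma_j(q(\lam)))\longrightarrow r(\lam)
\end{equation}
uniformly on a fixed neighbourhood. The zeros of these functions are relations with target $q$.

\begin{lem}\label{l:first}
Parameters with a relation are dense in $\Uu\cap\Bif$.
\end{lem}

\begin{proof}
By \ref{K4}, near any point of $\Uu\cap\Bif$ there is a hypersurface on which some repelling point is postcritical. By Definition \ref{d:U}, it contains a parameter with a balanced point $q\notin V_l$, and we can assume that $\tau_q\ne4$. The argument giving \eqref{e:retarget} yields a nearby parameter $\lam_1$ at which $q\in f^n(C)$ for some $n$. The point $q$ is still linearizable and outside $V_l$.

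Let $P(\lam,z)$ be a local equation of $f^n_\lam(C)$ near $(\lam_1,q)$. Take a disc through $\lam_1$, with coordinate $t$, on which $P(t,0)\not\equiv0$. Let $Y$ be the set of pairs $(t,f_t^n(c))$, where $c\in C$ and either $c\in V_l$ or $Df_t^n$ vanishes on $T_cC$. It is analytic, with finite fibres over the disc. So the projection to $B$ of its germ at $(0,0)$ is contained in the union of the axes and of finitely many curves. On each of these curves, some monomial $z_1^i/z_2^{i'}$, with $i,i'\ge1$, tends to a non-zero constant at the origin.

By Lemma \ref{l:regular}, we can choose more loops $g_\nu$ than there are curves, such that the points $g_\nu(0)$ are off the axes and each of the monomials takes distinct values on them. For large $j$, the equation $P(t,A_t^{-j}g_\nu(0))=0$ has a solution $t=t_{\nu,j}$ which is exponentially small in $j$. Hence $A_t^{-j}=A_0^{-j}(I+o(1))$ at this solution. It follows that no two of the points $A_t^{-j}g_\nu(0)$, taken at $t=t_{\nu,j}$, lie on the same curve. One of them thus gives a point outside $Y$, and therefore a relation with target $q$.
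\end{proof}

\subsection{The inductive step}

\begin{prop}\label{p:step}
Let $r_1,\dots,r_m$ be independent relations at $\lam\in\Uu$, with $1\le m<N$. Arbitrarily close to $\lam$ there are:
\begin{enumerate}[label=(\roman*)]
\item parameters with $m+1$ independent relations;
\item parameters at which $r_1,\dots,r_{m-1}$ vanish and which have a cycle, passing arbitrarily close to $J$, whose two eigenvalues are $0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $V$ be the common zero set of the $r_i$. By Definition \ref{d:U}, there is a parameter $\lam_1\in V$ close to $\lam$ with a balanced point $q\notin V_l$ whose ratio $\psi$ is non-constant on $V$. Moving $\lam_1$ in $V\cap\{|\psi|=1\}$, we can assume that it is \emph{good}: $V$ is smooth at $\lam_1$, $d\psi|_V\ne0$, and $\psi(\lam_1)$ has modulus $1$ and is not a root of unity.

At a good parameter we take a slice with coordinates $(\sigma,\lam')\in\C\times\C^m$, in which $V=\{\lam'=0\}$ and $\psi=\psi(\lam_1)e^\sigma$. If $r_m$ is replaced by a sufficiently close function, the system $r_1=\dots=r_m=\sigma=0$ still has an isolated solution near $\lam_1$ in the slice. Near this solution the new relations are independent and $\psi$ is non-constant on their zero set, so there are good parameters again. By \eqref{e:retarget}, we can thus assume that the target of $r_m$ is $q$.

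\smallskip\noindent\emph{Normalization of the sheet.}
Let $\kappa$ be the slope at $q$ of the sheet $\{P=0\}$ of $r_m$. We claim that we can assume $\kappa\in\C^*$. If $\kappa\in\{0,\infty\}$, Lemma \ref{l:twist} gives a loop $g$ with $H_g^{-1}(\kappa)\in\C^*$. Replace $P(\lam,z)$ by $P(\lam,A^{-n}g(z))$, with $n$ large. At the new solution in $\{\sigma=0\}$, the slope of the new sheet is $H_g^{-1}(\psi^{-n}\kappa_n)$, where $\kappa_n\to\kappa$. Since $|\psi|=1$ there, this slope tends to $H_g^{-1}(\kappa)$. Passing to a nearby good parameter proves the claim.

From now on, $n\to\infty$ along a sequence such that $\psi(\lam_1)^n\to1$, and we set $\sigma=s/n$. Then $\psi^n\to e^s$, locally uniformly in $s\in\C$.

\smallskip\noindent\emph{Proof of (i).}
Take a repelling point $p=(p_1,p_2)\in B$ with $p_1p_2\ne0$, and set
\[r_{m+1}(\lam):=P(\lam,A^{-n}p(\lam)).\]
Its zeros near $\lam_1$ are relations with target $p$. On $V$ we have $P=P_1z_1+P_2z_2+O(|z|^2)$, and $P_1P_2\ne0$ because $\kappa\in\C^*$. Therefore, on $\{\lam'=0\}$,
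\[\beta^nr_{m+1}\longrightarrow P_1p_1e^s+P_2p_2,\]
with the coefficients evaluated at $\lam_1$. The limit has isolated zeros. So $r_1,\dots,r_{m+1}$ have an isolated common zero in the slice, close to $\lam_1$.

\smallskip\noindent\emph{Proof of (ii).}
Let $c$ be the critical point of the relation $r_m$. As $c\notin V_l$, it has a regular preimage $z_0\in B$. Let $G$ be the iterate of $f$ which sends $z_0$ to $c$ and then to $q$, seen as a germ with values in $B$. At $\lam_1$, the matrix $DG(z_0)$ has rank one, and its image has slope $\kappa\in\C^*$.

We can assume that the slope $\kappa'$ of its kernel is in $\C^*$ as well. Otherwise, take a loop $g$ with $H_g(\kappa')\in\C^*$ and replace $z_0$ by $g(A^{-j}z_0)$, with $j$ large. All the entries $G_{ii'}$ of $DG(z_0)$ are then non-zero.

Parametrize the preimage of $C$ through $z_0$ as $z=z(\lam,w)$, with $z(\lam_1,0)=z_0$. Along it, $\det DG=0$. Consider the following $m+2$ equations in the $m+2$ unknowns $(s,\lam',w)$:
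\begin{equation}\label{e:sink}
r_1=\dots=r_{m-1}=0,\qquad G(z)=A^{-n}z,\qquad G_{11}(z)+\psi^nG_{22}(z)=0.
\end{equation}
They converge locally uniformly to the system
\[r_1=\dots=r_{m-1}=0,\qquad G(z)=0,\qquad G_{11}(z)+e^sG_{22}(z)=0,\]
in which all functions are evaluated at $\sigma=0$. The equation $G(z)=0$ is equivalent to $r_m=0$ together with one equation determining $w$. So the first $m+1$ equations have the isolated solution $(\lam',w)=(0,0)$. The last one then has isolated solutions in $s$.

By the stability of isolated zeros, \eqref{e:sink} has a solution for large $n$, at a parameter tending to $\lam_1$. The point $z$ is fixed by $A^n\circ G$, hence periodic, and its orbit contains $A^{-n}z$, which tends to $q\in J$. The matrix $A^nDG(z)$ has determinant $0$ and trace $\alpha^n(G_{11}+\psi^nG_{22})=0$.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

Let $\mathfrak g$ be the Green function of the segment $[0,4]$ and let $\nu$ be its equilibrium measure. For a repelling point $q$, the function $\tau_q$ is non-constant by (c). The current
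\[S_q:=dd^c(\mathfrak g\circ\tau_q)=\int[\tau_q=s]\,d\nu(s)\]
has continuous potential, and its support is the set where $q$ is balanced.

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\Uu$ be as in Definition \ref{d:U}. If a map has a balanced point $q$, then by Lemma \ref{l:typical} it is a limit of typical parameters in $\Supp S_q$. These belong to $\overline\Uu$ by Proposition \ref{p:robust}. Hence $\Hh_d\setminus\Dd=\overline\Uu$.

By Lemma \ref{l:first} and $N-1$ applications of Proposition \ref{p:step}(i), parameters with $N$ independent relations are dense in $\Uu\cap\Bif$. Lemma \ref{l:supp} gives $\Uu\cap\Bif\subset\Supp T^N$. Since the supports of the $T^m$ decrease with $m$, this proves (1).

For $j\ge1$, let $\mathcal G_j$ be the set of parameters in $\Uu\cap\Bif$ having an attracting cycle at distance less than $1/j$ from $J$. It is relatively open, by the lower semicontinuity of $J$. To see that it is dense, start from two independent relations $r_1,r_2$ and apply Proposition \ref{p:step}(ii). The parameter obtained lies in $\{r_1=0\}$, hence in $\Bif$. As each attracting cycle is at positive distance from $J$, all the maps in the residual set $\bigcap_j\mathcal G_j$ satisfy (2).
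\end{proof}

\begin{proof}[Proof of Corollary \ref{c:tri}]
A generic map lies in $\Uu\cup\Dd$ and outside the boundary of $\Bif$. It is thus stable, or in $\Dd$, or in the interior of $\Uu\cap\Bif$, where Theorem \ref{t:main}(2) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:crit}]
Since $L$ is continuous, $T\wedge[\tau_q=s]$ depends continuously on $s$. As $\Supp\nu=[0,4]$, we get $f\in\Supp(T\wedge S_q)$. By Lemma \ref{l:typical}, this support contains a typical parameter $\lam_0$ arbitrarily close to $f$.

The level sets of $\tau_q$ are smooth near $\lam_0$, by (c). Arbitrarily close to $\lam_0$, one of the level sets $\{\tau_q=s\}$ with $s\in[0,4]$ bifurcates. By \ref{K4}, it contains a parameter $\lam_1$ at which a repelling point is postcritical, non-persistently in the level set. This condition defines a hypersurface of $\Hh_d$ through $\lam_1$, contained in $\Bif$, on which $\psi$ is non-constant. Since $|\psi(\lam_1)|=1$, the hypersurface meets both sides of $\{|\psi|=1\}$ near $\lam_1$. It therefore meets $\Uu$, by Proposition \ref{p:robust}.
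\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ex}]
Let $q$ be a balanced cycle of $f$ for which the hypothesis of Theorem \ref{t:crit} fails, and let $Z:=\{\tau_q=\tau_q(f)\}$, restricted to a small neighbourhood of $f$. By continuity, $L$ is pluriharmonic on a resolution of $Z$. It is then harmonic on every holomorphic disc in $Z$, because such a disc lifts to the resolution locally, outside a discrete set.

Let $f$ be a Latt\`es map. Its cycles outside $PC$ are balanced, since $f$ lifts to a similarity of a torus. We have $L\ge\log d$ on $\Hh_d$, with equality exactly at Latt\`es maps \cite{BrD1,BDu}. By the minimum principle, $Z$ would consist of Latt\`es maps. This is impossible: up to conjugacy, they form countably many families of dimension at most $4<N-1$.

Let now $f$ be the symmetric square of a rational map $R$, and let $b$ be a repelling point of $R$ of period at least $3$. The periodic point $\{b,R(b)\}$ has two equal eigenvalues, and this persists among symmetric squares. In that family $L=2L(R)$, which is not pluriharmonic near a non-$J$-stable map. For $(P,P)$, use the point $(b,b)$ in the same way.
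\end{proof}

\begin{proof}[Proof of Corollary \ref{c:open}]
Let $P$ be a non-$J$-stable polynomial of degree $d$ with a repelling cycle outside its postcritical set, and let $\chi>0$ be the Lyapunov exponent of this cycle. The polynomial $Q(w)=w^d+\rho w$ has fixed points with multipliers $\rho$ and $\rho'=d-(d-1)\rho$. Choose $\rho$ so that these points are not postcritical and
\[0<\log|\rho|<\chi<\log|\rho'|.\]
This gives two repelling points of $(P,Q)$ outside $PC$, joined in both directions by regular inverse branches.

Consider the skew products $(z,w)\mapsto(\tilde P(z,w),\tilde Q(w))$ in a small ball around $(P,Q)$. Let $\varphi_1,\varphi_2$ be the ratios of the horizontal to the vertical multiplier at the two points, so that $|\varphi_1|>1>|\varphi_2|$. For large $n_1,n_2$, there is a repelling cycle in $J$ spending $n_1$ periods near the first point and $n_2$ periods near the second. The logarithm of the modulus of its ratio is
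\[n_1\log|\varphi_1|+n_2\log|\varphi_2|+O(1),\]
uniformly on the ball. The real-analytic function $\log|\varphi_1|/\log|\varphi_2|$ is non-constant, as one sees by varying $\rho$. By the intermediate value theorem, maps with a balanced cycle are dense in the ball.

By \cite[Corollary 1.2 and its proof]{Taf}, some skew product in this ball lies in the interior of $\Bif$ in $\Hh_d$. So this interior meets $\Hh_d\setminus\Dd=\overline\Uu$, and hence it meets $\Uu$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{l:twist}}

By \eqref{e:compose}, the closure of the set of the $H_g$ in $\mathrm{PGL}_2(\C)$ is a semigroup, since $\psi^n$ accumulates at $1$. If the lemma fails, the orbit of $\kappa$ under this semigroup, or under its inverse, is a subset $\Ww$ of $\{0,\infty\}$ preserved by all the $H_g$. We see $\Ww$ as a constant web on $B$, with one or two directions. We will extend it to $\P^2$ and obtain a solution of \eqref{e:X}.

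\smallskip\noindent\emph{Step 1: local invariance.}
Let $\gamma$ be an inverse branch with values in $B$, defined on a connected open subset of $B$ which meets $J$. Then $\gamma$ preserves $\Ww$. Indeed, if $g$ is a loop with $g(0)$ in the domain of $\gamma$, then $\gamma\circ g$ is a loop, so $D\gamma(g(0))$ preserves $\Ww$. By Lemma \ref{l:regular}, these points $g(0)$ are not contained in a proper analytic subset of the domain.

\smallskip\noindent\emph{Step 2: continuation.}
Fix $b\in(J\cap B)\setminus PC$, a bidisc $B'\Subset B$ centred at $q$, and $\eta<\mu(B')/3$. Set $l':=l(\eta,d)$. Take $x\notin V_{l'}$ with $x\ne b$, and let $\Lambda$ be the line through $b$ and $x$. Let $\Delta\Subset\Lambda\setminus V_{l'}$ be a Jordan domain containing $b$ and $x$.

By \ref{K2} and \ref{K3}, for large $n$ some inverse branch $\gamma$ of $f^n$ near $\Delta$ satisfies $\gamma(x)\in B'$ and $\gamma(\Delta)\subset B$. By Step 1, $\gamma^*\Ww$ is an analytic continuation along $\Delta$ of the germ of $\Ww$ at $b$.

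Given two such domains, the choice of $\eta$ ensures that some preimage of $x$ in $B'$ is reached by such a branch on each of them. So the germ obtained at $x$ does not depend on $\Delta$. The same branch $\gamma$ gives the continuation along nearby lines through $b$. Hence these germs define a holomorphic web on $\P^2\setminus V_{l'}$, which we still denote by $\Ww$.

This web is invariant. Near a point $y\in f^{-1}(b)$ it equals $\gamma^*\Ww$ for a branch $\gamma$ with values in $B$. Step 1, applied to $\gamma\circ f^{-1}$ near $b$, gives $f^*\Ww=\Ww$ near $y$, and therefore everywhere.

By \ref{K3}, every point of $V_{l'}$ has a preimage outside $V_{l'}$ under some $f^n$. Near that preimage, the pull-backs by the finite map $f^n$ of the ratios of the coefficients of $\Ww$ are meromorphic, by invariance. So these ratios extend meromorphically across $V_{l'}$, and $\Ww$ is algebraic.

\smallskip\noindent\emph{Step 3: degrees.}
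The web is defined by a section $\omega$ of $\Sym^2\Omega^1_{\P^2}(e)$ with finitely many zeros; if $\Ww$ has only one direction, we take the square of a $1$-form. Restricting to a general line shows that $e\ge4$.

Invariance gives $f^*\omega=\phi\,\omega$ for a homogeneous polynomial $\phi$ of degree $(d-1)e$. Multiplying by the adjugate of $Df$, we see that $\phi$ divides the square of the Jacobian. The Jacobian is irreducible of degree $3(d-1)$, since $C$ is smooth and reduced. Hence $e=6$, and $\phi$ is a constant multiple of the square of the Jacobian. Under the isomorphism $\Sym^2\Omega^1_{\P^2}(6)\simeq\Sym^2T\P^2$, the identity $f^*\omega=\phi\,\omega$ becomes \eqref{e:X}. This contradicts $f\in\Hh'$. \qed

\end{document}
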